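\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\sect}[1]{\stepcounter{section}\section*{Section \thesection. #1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}

\title{Sharp asymptotics for $k$-fold sum and product sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\sect{The results and the plan of the proof}

For a finite set $A\subset\Z$, let $kA$ and $A^{(k)}$ be the sets of sums and of products of $k$ elements of $A$. Define $b(k,N)$ by
\[
\min_{A\subset\Z,\ |A|=N}\ \max\big(|kA|,|A^{(k)}|\big)=N^{b(k,N)},
\]
and put
\[
g(u)=u\log(1+1/u)+\log(1+u).
\]
Logarithms are natural unless a base is shown. We determine $b(k,N)$ asymptotically for $k$ from $\log N$ up to $\exp(N^{o(1)})$.

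\begin{theorem}
Let $N\to\infty$, and let $k$ satisfy $k\ge\log N$ and $\log\log k=o(\log N)$. Then
\begin{equation}\label{asym}
b(k,N)=(1+o(1))\,\frac{\log k}{g(u)},\qquad\text{where } u=\frac{\log k}{\log\log N}.
\end{equation}
\end{theorem}

At $u=1$ the main term is $\frac12\log_2k$. This lower bound persists for all larger sets, even for the geometric mean of the two cardinalities.

\begin{theorem}
There is an absolute constant $C$ such that, if $k\ge3$ and $A\subset\Z$ has $N\ge e^k$ elements, then
\begin{equation}\label{prod}
|kA|\cdot|A^{(k)}|\ \ge\ N^{\log_2k-C\sqrt{\log k\,\log\log k}}.
\end{equation}
In particular, for $b\ge2$ there is $k=4^{\,b+O(\sqrt{b\log b})}$ such that $|kA|>N^b$ or $|A^{(k)}|>N^b$ whenever $N\ge e^k$.
\end{theorem}

By Theorem 1, the coefficient of $\log_2k$ in \eqref{prod} is best possible for $N=\lceil e^k\rceil$.

Erd\H os and Szemer\'edi [E-S] conjectured that $b(k,N)\to k$ when $k$ is fixed and $N\to\infty$. Bourgain and Chang [B-C] proved that $b(k,N)$ tends to infinity with $k$. Their argument gives $b(k,N)\gg(\log k)^{1/4}$, that is, $k=C^{b^4}$. P\'alv\"olgyi and Zhelezov [P-Z] improved this to
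\begin{equation}\label{PZ}
b(k,N)\gg\frac{\log k}{\log\log k}.
\end{equation}
They also recorded an example, going back to [E-S], which attains this order for one value of $N$, small compared with $k$. Theorems 1 and 2 gain an unbounded factor over \eqref{PZ} as soon as $\log\log N\ge(\log k)^{1-o(1)}$. Theorem 1 describes the whole passage from the order $\log k/\log\log k$ to the order $\log k$, with the exact constant.

For real sets, Mudgal's work [Mu], combined with [G-G-M-T], gives an exponent $\gg(\log k)^{1/8}$. Bloom, Sawin, Schildkraut and Zhelezov [B-S-S-Z] constructed arbitrarily large real sets with exponent $O(\log k/\log\log k)$. So Theorem 2 is false over $\mathbb R$.

We do not prove the Erd\H os--Szemer\'edi conjecture. For fixed $k$ and $N\to\infty$ our exponent is still logarithmic in $k$.

The extremal sets in Theorem 1 consist of smooth numbers. Let $A_{n,r}$ be the set of products of at most $n$ factors taken from the first $r$ primes, and let $P_r$ be the $r$-th prime. Then
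\begin{equation}\label{example}
|A_{n,r}|=\binom{n+r}{r},\qquad |kA_{n,r}|\le kP_r^{\,n},\qquad
|A_{n,r}^{(k)}|=\binom{kn+r}{r}\le\Big(e+\frac{ekn}{r}\Big)^r .
\end{equation}
For every $u>0$ we have $\log\binom{n+r}{r}\le n\log(1+1/u)+r\log(1+u)$. Our main estimate says that this inequality nearly holds for an arbitrary set, with $n$ read off from $|kA|$ and $r$ from $|A^{(k)}|$.

\begin{proposition}
There is an absolute constant $C_0\ge1$ with the following property. Let $0<\ve\le1/20$, $b\ge1/\ve$ and $\Lambda=b^{C_0/\ve}$. Let $A$ be a set of $N\ge2$ positive integers with $|kA|,|A^{(k)}|\le N^b$. Then, for every integer $y$ with $2\le y\le k/\Lambda$ and every $u\ge1/b$,
\begin{equation}\label{main}
(1-18\ve)\log N\le\frac{\log|kA|}{\log y}\log\Big(1+\frac1u\Big)
+\frac{\log|A^{(k)}|}{\log(k/\Lambda)}\log(1+u)+9y\log b .
\end{equation}
\end{proposition}

\noindent{\bf Proof of Theorems 1 and 2 from Proposition 3.}
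We may suppose that $k$ is large. Take
\[
\ve=\Big(\frac{\log\log k}{\log k}\Big)^{1/2},\qquad b=2\log k,
\]
so that $\log\Lambda=O(\ve\log k)$. In proving the lower bounds we may assume $|kA|,|A^{(k)}|\le N^{\log_2k}$. One of $A$ and $-A$ has at least $N/3$ positive elements, and we apply Proposition 3 to these. This changes $\log N$ by $O(1)$.

For Theorem 2, take $u=1$ and $y=\lfloor k/\Lambda\rfloor$. Then $\log y=(1-O(\ve))\log k$ and $9y\log b\le\ve k\le\ve\log N$. Hence \eqref{main} gives \eqref{prod}.

For the lower bound in Theorem 1, write $\max(|kA|,|A^{(k)}|)=N^\beta$. If $k\le N$, take $u$ as in \eqref{asym} and
\begin{equation}\label{choicey}
y=\Big\lfloor\min\Big(\frac k\Lambda,\ \frac{\log N}{(\log\log N)^2}\Big)\Big\rfloor .
\end{equation}
Then $\log y=(1-o(1))\log\log N$ and $y\log b=o(\log N)$, so \eqref{main} gives $1-o(1)\le\beta g(u)/\log k$.

If $k>N$, use \eqref{main} with $y=2$ and with $\log k$ in place of $u$. This gives $\beta\ge(1-o(1))\log k/\log\log k$. In this case the $u$ of \eqref{asym} lies between $\log k/\log\log k$ and $\log k$, so $g(u)=(1+o(1))\log\log k$, as required.

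For the upper bound, fix $0<\delta<1$ and put
\[
r=\lceil(1+\delta)\log N/g(u)\rceil,\qquad n=\lceil ur\rceil .
\]
Since $\log4\le g(u)=o(\log N)$, we have $r\to\infty$ and $r\le2\log N$. Stirling's formula gives $\log|A_{n,r}|\ge rg(u)-O(\log r)\ge\log N$. Also $\log P_r\le(1+o(1))\log\log N$. By \eqref{example}, both $|kA_{n,r}|$ and $|A_{n,r}^{(k)}|$ are at most $k^{(1+o(1))r}$. Take any $N$ elements of $A_{n,r}$, and then let $\delta\to0$.\qed

\medskip
The proof of Proposition 3 has three parts. First we find at most about $\log|A^{(k)}|/\log k$ primes whose valuations separate a large subset of $A$. Next we arrange this subset in a tree according to these valuations, as in [P-Z]. We bound its size in terms of the average number $R$ of branches of smaller valuation that one passes on the way to a leaf. An inequality of Chang [Ch] lets us ignore the thin branches in this count.

The third part shows that each branch counted by $R$ contributes a factor of almost $y$ to $|kA|$. Here it matters that fewer than $y$ primes are smaller than $y$. The obvious argument spends $y$ summands on each branch, which we cannot afford when $k$ is small compared with $R$. Instead we put the primes in random order and split them into blocks, and let the same summands serve a whole block. An entropy estimate shows that the primes within a block hardly interfere with one another.

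\sect{Preliminary estimates for iterated sumsets}

All random variables take finitely many values, and $H$ denotes Shannon entropy. We write
\[
q(Y\mid W)=\min_f\ \Pr\big(Y\ne f(W)\big)
\]
for the least probability of error in guessing $Y$ from $W$. For the binary entropy function we use the bound
\begin{equation}\label{binent}
\mathsf h(x)=-x\log x-(1-x)\log(1-x)\le2\sqrt{x(1-x)},
\end{equation}
which follows from $\log(1/x)\le(1-x)/\sqrt x$ on $(0,1]$.

\begin{lemma}\label{heavy}
Let $z\ge2$ be an integer and $0<\eta\le1/2$. Let $G_0\supset\dots\supset G_n=\{0\}$ be abelian groups such that each $G_{i-1}/G_i$ is infinite cyclic or has prime order at least $z$. Let $X$ be a random element of a finite set $B\subset G_0$, and put
\[
I=\{i:\ q(X+G_i\mid X+G_{i-1})\ge\eta\}.
\]
If $k\ge4z\eta^{-3}$, then $\log|kB|\ge(1-\eta)|I|\log z$.
\end{lemma}

\begin{proof}
Let $Z$ be a finite nonempty subset of a coset of $G_{i-1}$. Say that $Z$ \emph{supports} a vector $(t_i,\dots,t_n)$ of nonnegative integers if at least $t_i+1$ cosets of $G_i$ meet $Z$ in a set supporting $(t_{i+1},\dots,t_n)$. A singleton supports the empty vector.

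If $Z$ supports $t$, then $|Z|\ge\prod_l(t_l+1)$. If $Z$ supports $t$, $Z'$ supports $t'$, and $t_l+t'_l<z$ for all $l$, then $Z+Z'$ supports $t+t'$. The last statement follows by downward induction on $i$ from the Cauchy--Davenport inequality in $G_{i-1}/G_i$.

\emph{Claim.} Every nonempty $J\subset I$ has a subset $J'$ with $|J'|\ge\eta^2|J|/9$ whose indicator vector is supported by $B$.

We use the count familiar from the theory of order shattering [A-R-S]. For $Z$ in a coset of $G_i$, let $\mathcal F_i(Z)$ be the family of subsets of $J\cap(i,n]$ whose indicator is supported by $Z$. Suppose $Z$ lies in a coset of $G_{i-1}$, and let $Z_1,Z_2,\dots$ be its nonempty intersections with cosets of $G_i$. Then $\mathcal F_{i-1}(Z)$ contains every $\mathcal F_i(Z_l)$. If $i\in J$ and $l\ne l'$, it also contains $\{i\}\cup J'$ for each $J'\in\mathcal F_i(Z_l)\cap\mathcal F_i(Z_{l'})$, and so
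\[
|\mathcal F_{i-1}(Z)|\ge|\mathcal F_i(Z_l)|+|\mathcal F_i(Z_{l'})| .
\]
Thus the numbers $f_i=|\mathcal F_i(B\cap(X+G_i))|$ are nonincreasing, and $f_n=1$. For $i\in J$ we have $f_{i-1}\ge2f_i$ unless $X+G_i$ is one particular coset, determined by $X+G_{i-1}$. So $f_{i-1}\ge2f_i$ with probability at least $\eta$. Taking expectations gives $\log|\mathcal F_0(B)|\ge\eta|J|\log2$.

By \eqref{binent}, the number of subsets of $J$ of size at most $\eta^2|J|/9$ is at most $\exp(2\eta|J|/3)$. Since $2/3<\log2$, the claim follows.

Apply the claim repeatedly, each time removing the set found. We obtain at most $\lceil9\eta^{-2}\log(1/\eta)\rceil\le4\eta^{-3}$ disjoint sets with supported indicators, whose union $I'$ has at least $(1-\eta)|I|$ elements. Add each of these indicators $z-1$ times, and use the zero vector for the remaining summands. Then $kB$ supports $(z-1)1_{I'}$, so $|kB|\ge z^{|I'|}$.
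\end{proof}

The next lemma deals with coordinates that are easy to guess. Its doubling step is of the kind used in polar coding [Ar].

\begin{lemma}\label{light}
Let $c_0=e^{-64}/64$. Let $X=(X_1,\dots,X_n)$ be a random element of a finite set $B\subset\Z^n$, and put
\[
q_i=q(X_i\mid X_1,\dots,X_{i-1}),\qquad h_i=H(X_i\mid X_1,\dots,X_{i-1}).
\]
If $m$ is a power of $2$, then
\[
\sum_{i:\ q_i\le c_0/m}h_i\le m^{-1/2}\log|mB| .
\]
\end{lemma}

\begin{proof}
Let $Y$ be integer valued, and let $(Y',W')$ be an independent copy of a pair $(Y,W)$. Put $\bar q=q(Y\mid W)$ and $\bar h=H(Y\mid W)$. Adding the best guesses shows that $q(Y+Y'\mid W,W')\le2\bar q$. We first prove that
\begin{equation}\label{double}
H(Y+Y'\mid W,W')\ge\tfrac32\bar h\qquad\text{if }\bar q\le c_0 .
\end{equation}

Fix the values of $W$ and $W'$, and translate so that $0$ is a most likely value of both $Y$ and $Y'$. Under this conditioning let $q=\Pr(Y\ne0)$, $q'=\Pr(Y'\ne0)$ and $h=H(Y)$. Let $F$ be the indicator of the event that $Y$ and $Y'$ are both nonzero. Then $H(F)\le2\sqrt{qq'}$.

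The event $F=1$ contributes at most $qq'H(Y\mid Y\ne0)\le q'h$ to $H(Y\mid Y+Y',F)$. When $F=0$, the only uncertainty is which of $Y,Y'$ is nonzero. The two possibilities have probabilities $x=q(1-q')$ and $x'=q'(1-q)$, so this event contributes at most $(x+x')\,\mathsf h(x/(x+x'))\le2\sqrt{qq'}$. Hence
\begin{equation}\label{ambig}
H(Y\mid Y+Y')\le4\sqrt{qq'}+q'h .
\end{equation}

We have $h\ge-\log(1-q)\ge q$ and $h\ge q\log(1/q)$. Considering separately the cases $q\le e^{-64}$ and $q>e^{-64}$, we get $\sqrt q\le\frac18\sqrt h+e^{32}q$. Now average over $W$. Since $\bar q\le\min(c_0,\bar h)$,
\[
\E\sqrt q\le\tfrac18\sqrt{\bar h}+e^{32}\bar q\le\tfrac14\sqrt{\bar h}.
\]
Averaging \eqref{ambig} therefore gives $H(Y\mid Y+Y',W,W')\le(\frac14+c_0)\bar h\le\frac12\bar h$. As $H(Y,Y'\mid W,W')=2\bar h$, this proves \eqref{double}.

Let $X^1,\dots,X^m$ be independent copies of $X$. By the chain rule,
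\[
\log|mB|\ge\sum_iH\big(X_i^1+\dots+X_i^m\ \big|\ X_l^j:\ l<i,\ j\le m\big).
\]
If $q_i\le c_0/m$, we may apply \eqref{double} $\log_2m$ times. The $i$-th term is then at least $(3/2)^{\log_2m}h_i\ge m^{1/2}h_i$.
\end{proof}

\sect{Proof of Proposition 3, Part I: Choice of the primes}

We keep the hypotheses of Proposition 3 until the end of Section 5. Let $m$ be the power of $2$ with $b^4\le m<2b^4$. Since $b\ge20$, we have $2m^2\le b^9$. Also $m\le k$, because $k\ge2\Lambda$. Write $v_p$ for the $p$-adic valuation.

\medskip\noindent{\bf Step 1.} \emph{A small set of primes separates a large part of $A$.}

Send each $a\in A$ to its vector of valuations at the primes dividing some element of $A$. This turns $A^{(k)}$ into a $k$-fold sumset. Let $X$ be uniform on the image, and let $q_p,h_p$ be as in Lemma \ref{light}. Put
\[
S=\{p:\ q_p>c_0/m\}.
\]
Apply Lemma \ref{heavy} to the coordinate filtration, with $c_0/m$ in place of $\eta$ and with $z=\lceil k/\Lambda\rceil$. Its hypothesis on $k$ holds if $C_0$ is large enough. We get
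\begin{equation}\label{sizeS}
|S|\le\frac{\log|A^{(k)}|}{(1-\ve)\log(k/\Lambda)}\le2b\log N .
\end{equation}
By Lemma \ref{light},
\[
H\big((X_p)_{p\in S}\big)\ge\sum_{p\in S}h_p\ge\log N-m^{-1/2}b\log N\ge(1-\ve)\log N .
\]
So there is $A_1\subset A$ with $|A_1|\ge N^{1-\ve}$ on which $(v_p)_{p\in S}$ is injective.

\medskip\noindent{\bf Step 2.} \emph{Removal of the primes below $y$.}

For a nonempty set $Z\subset A$ put
\[
\sigma(Z)=\max_F\frac{F(0)^2}{\|F\|_{L^{2m}(\mathbb R/\Z)}^2},
\]
where $F(t)=\sum_{x\in Z}c_xe^{2\pi ixt}$ is nonzero and all $c_x\ge0$. The function $\sigma$ is monotone in $Z$ and equals $1$ on singletons. The Cauchy--Schwarz inequality for the coefficients of $F^m$ gives
\begin{equation}\label{sigmaup}
\sigma(Z)\le|mZ|^{1/m}\le N^{b/m}\le N^\ve .
\end{equation}

\begin{lemma}\label{chang}
If $v_p$ takes distinct constant values on the sets $Z_j$, then
\[
\sum_j\sigma(Z_j)\le2m^2\,\sigma\Big(\bigcup_jZ_j\Big).
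\]
\end{lemma}

\begin{proof}
This is a form of Chang's inequality [Ch], and we recall her argument. Choose $F_j$ extremal for $Z_j$, scaled so that $F_j(0)=\|F_j\|_{2m}^2=\sigma(Z_j)$. Let $F=\sum F_j$. In any solution of $x_1+\dots+x_m=x_{m+1}+\dots+x_{2m}$, the least valuation occurs at least twice. Hence
\[
\|F\|_{2m}^{2m}\le\binom{2m}2\sum_j\int|F_j|^2|F|^{2m-2}
\le2m^2\|F\|_{2m}^{2m-2}\sum_j\sigma(Z_j).
\]
Since $F(0)=\sum_j\sigma(Z_j)$, the lemma follows.
\end{proof}

Partition $A_1$ according to the valuations at the primes of $S$ that are smaller than $y$. Applying Lemma \ref{chang} once for each of these primes shows that there are at most $(2m^2)^y\sigma(A_1)\le b^{9y}N^\ve$ classes. Let $B$ be a largest class. Then
\begin{equation}\label{sizeB}
\log|B|\ge(1-2\ve)\log N-9y\log b .
\end{equation}
Put $S_1=\{p\in S:p\ge y\}$ and $D=|S_1|$. The map $(v_p)_{p\in S_1}$ is injective on $B$. If $D=0$, then $|B|=1$ and \eqref{sizeB} already gives \eqref{main}. So we assume $D\ge1$.

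\sect{Proof of Proposition 3, Part II: Counting in the tree}

Put $\eta=b^{-1/\ve}$, so that $\eta\le\ve$. Fix an ordering $\pi=(p_1,\dots,p_D)$ of $S_1$. For $a\in B$ and $0\le i\le D$ let
\[
B_i(a)=\{x\in B:\ v_{p_l}(x)=v_{p_l}(a)\text{ for all }l\le i\}.
\]
For $i\ge1$, let $\mu_i$ be the law of $v_{p_i}(x)$ when $x$ is uniform on $B_{i-1}(a)$. It depends on $a$ and $\pi$.

Call the index $i$ \emph{rare} for $a$ if $\mu_i(v_{p_i}(a))<\eta$. Put $R_i(a)=0$ if $i$ is rare, and otherwise put
\[
R_i(a)=|\{e<v_{p_i}(a):\ \mu_i(e)\ge\eta\}| .
\]
Thus $R_i(a)\le1/\eta$. Let $R(a)=\sum_iR_i(a)$, and let $\rho(a)$ be the number of rare indices. Since $\prod_i\mu_i(v_{p_i}(a))=1/|B|$, we have
\begin{equation}\label{rare}
\rho(a)\le\frac{\log N}{\log(1/\eta)}=\frac{\ve\log N}{\log b}.
\end{equation}

\begin{lemma}\label{tree}
For every ordering $\pi$, with $a$ uniform on $B$,
\[
\log|B|\le\E_aR(a)\,\log(1+1/u)+D\log(1+u)+14\ve\log N .
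\]
\end{lemma}

\begin{proof}
Put $\theta=u/(1+u)$ and $w=b^{-12}$. We show by induction on $D$ that
\begin{equation}\label{kraft}
\sum_{a\in B}\theta^{R(a)}w^{\rho(a)}\le(1+u+b^{-3})^D\sigma(B)
\end{equation}
for every nonempty subset $B$ of $A$ whose elements are separated by $D$ given valuations. For $D=0$ both sides equal $1$.

For the inductive step, split $B$ into classes $Z_e$ according to the value $e$ of $v_{p_1}$. The indices $i\ge2$ contribute the same to $R$ and $\rho$ whether we compute in $B$ or in $Z_e$. The index $1$ gives the classes with $\mu_1(e)\ge\eta$ the weights $1,\theta,\theta^2,\dots$, in increasing order of $e$. It gives every other class the weight $w$. By monotonicity of $\sigma$ and Lemma \ref{chang}, the weighted sum of the $\sigma(Z_e)$ is at most
\[
\Big(\frac1{1-\theta}+2m^2w\Big)\sigma(B)\le(1+u+b^{-3})\sigma(B).
\]
The inductive hypothesis for the $Z_e$ now gives \eqref{kraft}.

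By Jensen's inequality, \eqref{kraft} implies
\[
\log|B|\le\E_aR(a)\log(1+1/u)+12\,\E_a\rho(a)\log b+D\log(1+u)+Db^{-3}+\log\sigma(B).
\]
The lemma follows from \eqref{rare}, \eqref{sizeS} and \eqref{sigmaup}.
\end{proof}

\sect{Proof of Proposition 3, Part III: Growth of the sumset}

From now on $\pi$ is a uniformly random ordering of $S_1$, and $a$ is uniform on $B$ and independent of $\pi$.

\begin{lemma}\label{growth}
If $K\ge2$ is an integer and $k\ge33K^5\eta^{-3}y$, then
\[
\E_{\pi,a}R(a)\le\frac{\log|kB|}{(1-\eta)\log y}+\frac{16}{\eta^2K}\big(D+\log|kB|\big).
\]
\end{lemma}

The proof has three steps. In the first two, $\pi$ and $a$ are fixed.

\medskip\noindent{\bf Step 1.} \emph{Division into blocks.}

Let $L=\lceil D/K^5\rceil$. The letter $s$ will run over the multiples of $L$ in $[0,D)$, and we put $s^+=\min(s+L,D)$. The intervals $(s,s^+]$ are the \emph{blocks}. There are at most $K^5$ of them. Put
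\[
Q_i=\prod_{l\le i}p_l^{\,v_{p_l}(a)} .
\]
Then $B_s(a)\subset Q_s\Z$. Let $\bar B_s$ be its image in $Q_s\Z/Q_{s^+}\Z$. With $j=\lceil32\eta^{-3}y\rceil$, we claim that
\begin{equation}\label{triang}
\sum_s\log|\bar B_s|\le\sum_s\log|j\bar B_s|\le\log|kB| .
\end{equation}
Indeed, choose a set $Z_s\subset jB_s(a)$ of representatives for $j\bar B_s$. A sum $\sum_sz_s$ with $z_s\in Z_s$ determines its terms: reduction modulo $Q_L$ gives $z_0$, and after subtracting $z_0$ we continue with the next block. All these sums lie in $k'B$ for one $k'\le K^5j\le k$. This proves \eqref{triang}.

\medskip\noindent{\bf Step 2.} \emph{Growth within a block.}

Let $X_s$ be uniform on $B_s(a)$. For $i\in(s,s^+]$ let $W_i$ be the residue of $X_s$ modulo $Q_{i-1}$. Let $\lambda_i$ be the law of $v_{p_i}(X_s)$, and let $\nu_i$ be its conditional law given $W_i$. Define
\[
\Delta_i=\E_{W_i}\|\nu_i-\mu_i\|_1\le2 .
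\]

Filter $Q_s\Z/Q_{s^+}\Z$ by the steps
\[
Q_{i-1}p_i^{\,e}\Z\supset Q_{i-1}p_i^{\,e+1}\Z\qquad\big(s<i\le s^+,\ \ 0\le e<v_{p_i}(a)\big).
\]
Each step has prime index at least $y$.

Let $e$ be counted by $R_i(a)$, and put $e'=v_{p_i}(a)$. Thus $e<e'$ and $\mu_i(e),\mu_i(e')\ge\eta$. For a given value of $W_i$, all the integers of valuation $e$ or $e'$ lie in one class modulo $Q_{i-1}p_i^{\,e}$. A guess for the class modulo $Q_{i-1}p_i^{\,e+1}$ is either divisible by $p_i^{\,e+1}$ or not. So it is wrong for all the integers of valuation $e$, or for all those of valuation $e'$. The probability of error for $X_s$ at this step is therefore at least
\[
\E_{W_i}\min\big(\nu_i(e),\nu_i(e')\big)\ge\eta-\Delta_i .
\]
Apply Lemma \ref{heavy} in each block, with $\eta/2$, $y$ and $j$ in place of $\eta$, $z$ and $k$. Together with \eqref{triang} this gives
\[
(1-\eta)\log y\sum_{i:\ \Delta_i\le\eta/2}R_i(a)\le\log|kB| .
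\]
If $\Delta_i>\eta/2$, then $R_i(a)\le1/\eta\le2\eta^{-2}\Delta_i$. Hence
\begin{equation}\label{RDelta}
R(a)\le\frac{\log|kB|}{(1-\eta)\log y}+2\eta^{-2}\sum_i\Delta_i .
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{Averaging over $\pi$ and $a$.}

In view of \eqref{RDelta}, it remains to prove
\begin{equation}\label{Delta}
\sum_i\E\Delta_i\le\frac8K\big(D+\log|kB|\big).
\end{equation}
The argument is related to the pinning lemma of [Mo] and [R-T]. If $L=1$, then $s=i-1$, $W_i=0$ and $\nu_i=\mu_i$, so every $\Delta_i$ vanishes. We may therefore assume $D>K^5$, so that $L\le2D/K^5$. Put $T=K^2L\le2D/K^3$.

For $1\le i\le D$ define
\[
\phi(i)=H\big(v_{p_i}(a)\ \big|\ \pi,\ v_{p_1}(a),\dots,v_{p_{i-1}}(a)\big).
\]
Because $\pi$ is uniform, $\phi(i)$ is also the entropy of the valuation at any one position, given $\pi$ and the valuations at any $i-1$ other positions. So $\phi$ is nonincreasing. Since $\sum_i\phi(i)=\log|B|$, it follows that
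\begin{equation}\label{phi}
\phi(i)\le i^{-1}\log|B| .
\end{equation}

Call the block $(s,s^+]$ \emph{inner} if $D/K\le s\le D-T-L$. The other blocks contain at most $D/K+3T\le5D/(2K)$ indices. They contribute at most $5D/K$ to \eqref{Delta}.

For an inner block put
\[
E_s=\E\log|\bar B_s|,\qquad \kappa_s=\phi(s+1)-\phi(s+T)+E_s/T,
\]
and let $i$ lie in this block. Given $\pi$, the laws $\lambda_i$ and $\mu_i$ are those of $v_{p_i}(a)$ conditioned on the first $s$ and the first $i-1$ valuations of $a$, respectively. By Pinsker's inequality,
\begin{equation}\label{pinsk1}
\E\|\mu_i-\lambda_i\|_1^2\le2\big(\phi(s+1)-\phi(i)\big)\le2\kappa_s .
\end{equation}

To compare $\nu_i$ with $\lambda_i$, write $V_l=v_{p_l}(X_s)$. The law of $(a,X_s,W_i)$ given $\pi$ depends only on $p_1,\dots,p_{i-1}$, and the remaining primes are in uniformly random order. So $H(V_l\mid W_i,a,\pi)$ is the same for all $l\ge i$. Moreover $W_i$ is determined by the image of $X_s$ in $\bar B_s$, so $H(W_i\mid a,\pi)\le E_s$. Hence
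\begin{align*}
T\,H(V_i\mid W_i,a,\pi)&\ge H(V_i,\dots,V_{i+T-1}\mid W_i,a,\pi)\\
&\ge H(V_i,\dots,V_{i+T-1}\mid a,\pi)-E_s\\
&=\phi(s+1)+\dots+\phi(s+T)-E_s\ \ge\ T\phi(s+T)-E_s .
\end{align*}
The equality holds because $X_s$ has the conditional law of $a$ given $\pi$ and the first $s$ valuations. For the same reason $H(V_i\mid a,\pi)=\phi(s+1)$. So the mutual information of $V_i$ and $W_i$, given $a$ and $\pi$, is at most $\kappa_s$. Pinsker's inequality gives $\E\|\nu_i-\lambda_i\|_1^2\le2\kappa_s$. With \eqref{pinsk1} we obtain
\[
\E\Delta_i\le2\sqrt{2\kappa_s}.
\]

We now sum over the inner blocks. We have $\phi(s+1)\le\phi(s)$, and the sum of $\phi(s)-\phi(s+T)$ telescopes, leaving at most $T/L$ positive terms. By \eqref{phi}, each of them is at most $(K/D)\log|B|$. Using \eqref{triang} for the $E_s$, we get
\[
\sum_{s\ \mathrm{inner}}L\kappa_s\le\frac{TK}{D}\log|B|+\frac LT\log|kB|\le\frac3{K^2}\log|kB| .
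\]
By the Cauchy--Schwarz inequality, the inner blocks contribute at most
\[
\frac2K\sqrt{6D\log|kB|}\le\frac3K\big(D+\log|kB|\big)
\]
to \eqref{Delta}. This proves \eqref{Delta} and Lemma \ref{growth}.\qed

\medskip\noindent{\bf End of the proof of Proposition 3.}

Take $K=\lceil48b^3\eta^{-2}\rceil$. If $C_0$ is large enough, then $33K^5\eta^{-3}\le\Lambda$, so Lemma \ref{growth} applies. We have $D+\log|kB|\le3b\log N$ by \eqref{sizeS}, and $\log(1+1/u)\le b$. Therefore
\[
\E_{\pi,a}R(a)\,\log(1+1/u)\le\frac{\log|kA|}{(1-\ve)\log y}\log(1+1/u)+\ve\log N .
\]
Average Lemma \ref{tree} over $\pi$, and insert this bound together with \eqref{sizeS} and \eqref{sizeB}. The result is
\[
(1-17\ve)\log N\le\frac1{1-\ve}\bigg(\frac{\log|kA|}{\log y}\log\Big(1+\frac1u\Big)
+\frac{\log|A^{(k)}|}{\log(k/\Lambda)}\log(1+u)\bigg)+9y\log b .
\]
Multiplying by $1-\ve$ gives \eqref{main}.\qed

\sect{Remarks}

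(1) Proposition 3 also gives the sharp trade-off between sums and products. Fix $\alpha,\beta>0$, let $N$ be large, and let $\log N\le k\le N$. Consider the conditions
\[
A\subset\Z,\qquad|A|=N,\qquad|kA|\le N^{\alpha\log\log N},\qquad|A^{(k)}|\le N^{\beta\log k},
\]
and put $\gamma=(\alpha+\beta)\log(\alpha+\beta)-\alpha\log\alpha-\beta\log\beta$. Then such a set exists if $\gamma>1$, and does not exist if $\gamma<1$.

For $\gamma>1$, use \eqref{example} with $n=\lfloor(1-\delta)\alpha\log N\rfloor$, $r=\lfloor(1-\delta)\beta\log N\rfloor$ and $\delta$ small. For $\gamma<1$, argue as in Section 1 with $b=2(1+\alpha+\beta)\log k$, $u=\alpha/\beta$ and $y$ as in \eqref{choicey}. Then \eqref{main} reads $1-o(1)\le\gamma$.

\medskip
(2) Clearing denominators shows that Theorems 1 and 2 also hold for sets of rational numbers.

\medskip
(3) For $k\le\log N$, the example \eqref{example} with $n=r$ gives $b(k,N)\le(\frac12+o(1))\log_2\log N$. So, as $k\to\infty$ in this range,
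\[
\Big(\frac12-o(1)\Big)\log_2k\ \le\ b(k,N)\ \le\ \Big(\frac12+o(1)\Big)\log_2\log N .
\]
The two sides agree when $k=(\log N)^{1-o(1)}$. For smaller $k$ we have not determined $b(k,N)$ asymptotically. The upper bound shows that an exponent proportional to $k$, as predicted in [E-S], can hold only when $N$ is at least doubly exponential in $k$.

\end{document}
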